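# Veretennikov's theorem in Hilbert space for every initial condition, and the sharp Hölder threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $dX=(-\Lambda X+\Lambda^\theta B(t,X))\,dt+\Lambda^{-\gamma/2}dW$ in a Hilbert space, where $B$ is bounded and $\alpha$-Hölder, or only bounded and Borel if $\alpha=0$. If $\theta+(1-\alpha)(1+\gamma)/2<1$, we prove strong existence and pathwise uniqueness from every initial point. If the opposite strict inequality holds, even uniqueness in law can fail. The case $\alpha=\theta=\gamma=0$ removes the restriction to almost every initial condition from the theorem of Da Prato, Flandoli, Priola and Röckner. The proof starts from the iterated Itô–Tanaka argument of Fedrizzi and Flandoli.

## 1. Introduction

Let $H$ be a real Hilbert space with orthonormal basis $(e_k)_{k\ge1}$. Let $\Lambda e_k=\lambda_ke_k$ with $0<\lambda_1\le\lambda_2\le\cdots$, and put $S_t=e^{-t\Lambda}$. Fix $T>0$ and parameters satisfying
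$$\alpha,\theta\in[0,1),\qquad \gamma\ge0,\qquad \sum_k\lambda_k^{-1-\gamma}<\infty .$$
Let $W$ be a cylindrical Wiener process for a filtration $(\mathcal F_t)$ satisfying the usual conditions. The process $Z_t=\int_0^tS_{t-r}\Lambda^{-\gamma/2}dW_r$ has a continuous $H$-valued version (see [13] and [2, §2]). Consider
$$dX_t=\big(-\Lambda X_t+\Lambda^\theta B(t,X_t)\big)dt+\Lambda^{-\gamma/2}dW_t,\qquad X_0=x,\tag{1}$$
where $B:[0,T]\times H\to H$ is Borel. A *solution* is a continuous adapted process such that
$$X_t=S_tx+\int_0^t\Lambda^\theta S_{t-r}B(r,X_r)\,dr+Z_t .$$
It is *strong* if it is adapted to the augmented filtration of $W$.

Write $\|B\|_0=\sup|B|$. For $\alpha>0$ write $\|B\|_\alpha=\|B\|_0+\sup_t[B(t,\cdot)]_\alpha$, where $[\,\cdot\,]_\alpha$ is the Hölder seminorm. Define
$$\kappa=\theta+\tfrac12(1-\alpha)(1+\gamma).$$

### Results

**Theorem 1.** Suppose $\kappa<1$ and $\|B\|_\alpha\le M<\infty$. For every $x\in H$, equation (1) has a strong solution $X^x$, and pathwise uniqueness holds. For every $p\in[1,\infty)$ there is $C=C(\alpha,\theta,\gamma,\lambda_1,M,T,p)$ such that
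$$\Big\|\sup_{t\le T}|X^x_t-X^y_t|\Big\|_{L^p(\Omega)}\le C|x-y|\qquad(x,y\in H).\tag{2}$$

If the $\|\cdot\|_\alpha$-norm of $B$ is only finite on each ball of $H$, pathwise uniqueness still holds. Strong existence then holds if also $|B(t,y)|\le C(1+|y|)$.

**Theorem 2.** Suppose $\kappa>1$ and $\sup_k\lambda_{k+1}/\lambda_k<\infty$. There is a continuous, time-independent $B$ with $\|B\|_\alpha<\infty$ for which (1) has two strong solutions from $x=0$ whose laws at each time $t\in(0,T]$ are mutually singular.

We do not treat the borderline $\kappa=1$.

### Comparison with previous work

**Measurable drift.** Veretennikov [18] proved strong well-posedness for bounded Borel drift in $\mathbb R^d$. For $\theta=\gamma=0$, with $\Lambda^{-1+\delta}$ of trace class for some $\delta>0$, Da Prato, Flandoli, Priola and Röckner [5] proved pathwise uniqueness for *almost every* $x$ with respect to the invariant Gaussian measure; see also [6]. Uniqueness for every $x$ remained open, even for bounded continuous $B$ [16, §1]. The recent papers [1, 2] still record only the almost-everywhere result. Results such as [11] use the pointwise structure of the drift in a scalar heat equation and do not apply to general $B$.

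Theorem 1 settles this problem. It covers all bounded Borel drifts whenever $2\theta+\gamma<1$, the range in which weak uniqueness was studied in [3].

**Hölder drift, $\theta=0$.** Following Da Prato and Flandoli [4], the best result is that of Anzeletti, Butkovsky, Gerencsér and Shaposhnikov [2].

| Range of $\gamma$ | Condition in [2] | Theorem 1 |
|---|---|---|
| $0\le\gamma<1$ | $\alpha>\gamma/(\gamma+1)$ | bounded Borel |
| $1\le\gamma\le3/2$ | $\alpha>1/2$ | $\alpha>(\gamma-1)/(\gamma+1)$ |
| $3/2\le\gamma<3$ | $\alpha>\sqrt{(\gamma-1)/2}$ | $\alpha>(\gamma-1)/(\gamma+1)$ |
| $\gamma\ge3$ | not covered | $\alpha>(\gamma-1)/(\gamma+1)$ |

By Theorem 2, our threshold cannot be lowered. For the Dirichlet heat equation on $(0,1)^d$, with a suitable $\gamma>d/2-1$, we allow every bounded Borel $B:L^2\to L^2$ if $d\le3$, and every $\alpha>1-4/d$ if $d\ge4$.

**Hölder drift, $\theta>0$.** In our notation, Addona, Bignamini, Orrieri and Scarpa [1] prove pathwise uniqueness when $2\theta+\gamma\le1$, $\alpha>\gamma/(1+\gamma)$, and $\Lambda^{-2(1-\kappa)+\delta}$ is of trace class for some $\delta>0$. When $2\theta+\gamma=1$ they also need a smallness condition on $B$, whose removal they pose as an open problem. Theorem 1 replaces all these conditions by $\kappa<1$. (Their framework also allows some $\gamma<0$, which we do not consider.)

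In particular, for $\theta=1/2$, $\gamma=0$ and any $\alpha>0$, Priola's weak uniqueness theorem for Burgers and Cahn–Hilliard type equations [16, 17] is upgraded to pathwise uniqueness. Theorem 2 with $\gamma=0$, $\theta>1/2$ and $0<\alpha<2\theta-1$ gives the counterexamples conjectured in [17, Remark 3].

### Method

Fedrizzi and Flandoli [10] use only the *driftless* Kolmogorov equation. They replace an integral of a rough function $f$ along a solution by better terms plus an integral of a smaller function $\mathcal Tf$, and they iterate. This requires a gradient bound and control of a squared Hessian along the trajectory.

We show that the Hessian can be controlled in Hilbert–Schmidt norm, uniformly in the dimension and the starting point. To do so, we integrate by parts against the transition law of the Ornstein–Uhlenbeck process, whereas [5] uses its invariant law. This handles $\alpha=0$ (Section 3). For $\alpha>0$ we use a discrete martingale decomposition and a self-improving gradient bound (Section 4). Both arguments give dimension-free bounds on the derivative of the flow, from which Theorem 1 follows (Section 5). Section 6 proves Theorem 2.

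## 2. Dimension-free estimates for smooth equations

In Sections 2–5 we assume $\kappa<1$. Put $a=(1-\alpha)/2$, so that $\kappa=\theta+a+a\gamma$. If $\alpha=0$, let $\sigma=\gamma/2$. If $\alpha>0$, choose $\sigma\in(a\gamma,\,1-a-\theta)$. In both cases
$$\varepsilon:=1-a-\theta-\sigma>0 .$$
Fix $p\ge2$ with $p\varepsilon>2$; it suffices to treat such $p$. Write $|h|_\eta=|\Lambda^\eta h|$, $\|\xi\|_{p,\eta}=(\mathbb E|\xi|_\eta^p)^{1/p}$ and $\|\xi\|_p=\|\xi\|_{p,0}$. We often use $\|\Lambda^\eta S_t\|\le C_\eta t^{-\eta}$ for $\eta\ge0$.

In Sections 2–4 we replace $H$ by $\mathbb R^n=\operatorname{span}(e_1,\dots,e_n)$. A function $f(t,x)$ with values in some $\mathbb R^m$ is called *smooth* if it and all its $x$-derivatives are bounded and jointly continuous. We assume that $B$ is smooth and $\|B\|_\alpha\le M$.

Constants $C,C_1,C_2,\tau_0$ depend only on $\alpha,\theta,\gamma,\sigma,\lambda_1,M,T,p$. They do not depend on $n$, $m$ or the derivatives of $B$. A constant that may depend on these is written $C_{n,B}$. All time intervals lie in $[0,T]$.

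Let $X^{s,x}$ be the solution started from $x$ at time $s$, and let $J_{s,t}(x)=D_xX^{s,x}_t$. Then $\delta_t=J_{s,t}(x)h$ solves
$$\dot\delta_t=-\Lambda\delta_t+\Lambda^\theta DB(t,X_t)\delta_t ,$$
so $|\delta_t|\le C_{n,B}|h|$. For $s\le u\le t$ we have $\delta_t=J_{u,t}(X_u)\delta_u$, and the flow after time $u$ is independent of $\mathcal F_u$.

The following is the main estimate. It is proved in Sections 3 and 4.

**Proposition 3.** There are $\tau_0\in(0,1]$ and $C$ such that, for $0<t-s\le\tau_0$, all $x,h$ and all smooth $f$,
$$\Big\|\int_s^tDf(r,X^{s,x}_r)J_{s,r}(x)h\,dr\Big\|_p\le C\|f\|_\alpha(t-s)^{1-a}|h|_\sigma .$$

The next lemma does not depend on Proposition 3.

**Lemma 4.** Let $X=X^{s,x}$, $\tau\le1$ and $0\le\nu\le\sigma+\theta$. Let $\delta$ be a bounded measurable process. Suppose that, for $s<u<v\le s+\tau$ and all smooth $f$ on $[u,v]\times\mathbb R^n$,
$$\Big\|\int_u^vDf(r,X_r)\delta_r\,dr\Big\|_p\le N\|f\|_\alpha(v-u)^{1-a}(u-s)^{-\nu}.\tag{3}$$
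Put $K_t=\int_s^t\Lambda^\theta S_{t-r}DB(r,X_r)\delta_r\,dr$. Then, for $\eta\in[0,\sigma]$ and $s<t\le s+\tau$,
$$\|K_t\|_{p,\eta}\le CN(t-s)^{\varepsilon+\sigma-\eta-\nu}.$$
If $\eta+\nu=\sigma$, then also $\big\|\sup_{s\le t\le s+\tau}|K_t|_\eta\big\|_p\le CN\tau^\varepsilon$.

*Proof.* For $\beta\in\{0,\varepsilon/2\}$, define $K^\beta_t$ like $K_t$, with an extra factor $(t-r)^{-\beta}$ in the integrand. Let $\ell_j=2^{-j}(t-s)$. Split $(s,t)$ into the intervals $[s+\ell_j,s+2\ell_j]$ and $[t-2\ell_j,t-\ell_j]$, $j\ge2$. On each of them apply (3) to $f(r,\cdot)=(t-r)^{-\beta}\Lambda^{\theta+\eta}S_{t-r}B(r,\cdot)$. This gives
$$\|K^\beta_t\|_{p,\eta}\le CN\sum_{j}\Big(\ell_j^{1-a-\nu}(t-s)^{-\theta-\eta-\beta}+\ell_j^{1-a-\theta-\eta-\beta}(t-s)^{-\nu}\Big).$$
Both exponents of $\ell_j$ are at least $\varepsilon/2$, so the right side is at most $CN(t-s)^{\varepsilon+\sigma-\eta-\nu-\beta}$. Taking $\beta=0$ proves the first claim.

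For $\beta=\varepsilon/2>1/p$, use the factorization identity (cf. [7])
$$K_t=\frac{\sin\pi\beta}{\pi}\int_s^t(t-u)^{\beta-1}S_{t-u}K^\beta_u\,du .$$
Hölder's inequality gives $\sup_t|K_t|_\eta^p\le C\tau^{\beta p-1}\int_s^{s+\tau}|K_u^\beta|_\eta^p\,du$. Taking expectations proves the second claim. ∎

**Proposition 5.** For all $x,h$ and $0\le s<t\le T$,
$$\Big\|\sup_{s\le r\le T}|J_{s,r}(x)h|\Big\|_p\le C|h|,\qquad \|J_{s,t}(x)\Lambda^\theta h\|_p\le C(t-s)^{-\theta}|h| .$$

*Proof, given Proposition 3.* Let $\beta\in\{0,\theta\}$ and $\nu=\sigma+\beta$. Write
$$\delta_t=J_{s,t}(x)\Lambda^\beta h=S_{t-s}\Lambda^\beta h+K_t .$$
For $\tau\le\tau_0$, the number $N=\sup_{0<t-s\le\tau}(t-s)^\nu\|\delta_t\|_{p,\sigma}$ is finite. Proposition 3, applied conditionally on $\mathcal F_u$, gives (3) with constant $CN$. Lemma 4 with $\eta=\sigma$ yields $N\le C|h|+C\tau^\varepsilon N$. Hence $N\le C|h|$ for a fixed small $\tau$.

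Lemma 4 with $\eta=0$ now gives both estimates on $[s,s+\tau]$. They extend to $[s,T]$ by applying the first estimate conditionally on successive intervals of length $\tau$. ∎

## 3. Proof of Proposition 3 for $\alpha=0$

The substitution $y=\Lambda^{\gamma/2}x$ changes $(\theta,\gamma)$ to $(\theta+\gamma/2,0)$. It preserves $\varepsilon$ and the supremum norms of $B$ and $f$, and it turns $|\cdot|_\sigma$ into the Euclidean norm. So we may assume
$$\gamma=\sigma=0,\qquad \varepsilon=\tfrac12-\theta>0 .$$

Let $L=\frac12\Delta-\langle\Lambda x,\nabla\rangle$. Its semigroup is $R_tf(x)=\mathbb Ef(S_tx+Q_t^{1/2}\xi)$, where $\xi$ is standard Gaussian and $Q_t=(2\Lambda)^{-1}(1-S_{2t})$. Put $\Gamma_t=Q_t^{-1/2}S_t$. Its square has eigenvalues $2\lambda_k/(e^{2t\lambda_k}-1)$. Therefore
$$\|\Lambda^\eta\Gamma_t\|\le Ct^{-1/2-\eta}\quad(\eta\in\{0,\theta\}),\qquad Q_t^{-1}=2\Lambda+\Gamma_t^2\le2\Lambda+t^{-1}.\tag{4}$$

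With $F=f(S_tx+Q_t^{1/2}\xi)$, differentiation of the Gaussian density gives
$$\partial_iR_tf=(\Gamma_t)_{ii}\,\mathbb E[F\xi_i],\qquad \partial_i\partial_jR_tf=(\Gamma_t)_{ii}(\Gamma_t)_{jj}\,\mathbb E[F(\xi_i\xi_j-\mathbf 1_{i=j})].$$
Apply Bessel's inequality to each component of $F$ and sum over the components. We obtain
$$\|(DR_tf)\Lambda^\eta\|_{HS}\le Ct^{-1/2-\eta}\|f\|_0,\qquad \|D^2R_tf\|_{HS}\le Ct^{-1}\|f\|_0 .\tag{5}$$
Here the Hilbert–Schmidt norm sums over all indices, including the components of $f$.

Fix an interval $[s,t]$ of length $\tau\le1$. For smooth $f$ define
$$U_f(r,x)=\int_r^tR_{q-r}[f(q,\cdot)](x)\,dq .$$
This function is smooth and solves $(\partial_r+L)U_f=-f$, $U_f(t,\cdot)=0$. By (5),
$$\|DU_f(r,x)\Lambda^\eta\|_{HS}\le C(t-r)^{1/2-\eta}\|f\|_0\qquad(\eta\in\{0,\theta\}).\tag{6}$$
The Hessian bound in (5) just fails to be integrable in time. The next lemma is the substitute.

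**Lemma 6.** Let $\|f\|_0\le1$ and $g=\|D^2U_f\|_{HS}^2$. For every $x$ and $s\le u<v\le t$,
$$\int_u^vR_{r-u}[g(r,\cdot)](x)\,dr\le C(v-u)\Big(1+\log\frac{\tau}{v-u}\Big)^2 .$$
If $v=t$, the bound $C(t-u)$ holds.

*Proof.* First let $v=t$. Let $O$ be the Ornstein–Uhlenbeck process started from $x$ at time $u$. Let $V^l=\nabla U_f^l$, where $l$ indexes the components of $f$. Then
$$(\partial_r+L)V^l=\Lambda V^l-\nabla f^l,\qquad V^l(t,\cdot)=0 .$$
Evaluate all functions at $(r,O_r)$, and set
$$\mathcal E(r)=\sum_l\mathbb E\big(\|DV^l\|_{HS}^2+2|\Lambda^{1/2}V^l|^2\big),\qquad I=\int_u^t\mathcal E(r)\,dr<\infty .$$
Itô's formula for $|V^l|^2$ gives
$$I+\sum_l|V^l(u,x)|^2=2\int_u^t\sum_l\mathbb E\langle V^l,\nabla f^l\rangle\,dr .\tag{7}$$

For $r>u$, the law of $O_r$ is $N(S_{r-u}x,Q_{r-u})$. Put
$$d^l=\langle Q_{r-u}^{-1}(O_r-S_{r-u}x),V^l\rangle-\operatorname{div}V^l .$$
Gaussian integration by parts gives the standard divergence identities
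$$\mathbb E\langle V^l,\nabla f^l\rangle=\mathbb E[f^ld^l],\qquad \mathbb E(d^l)^2=\mathbb E|Q_{r-u}^{-1/2}V^l|^2+\mathbb E\operatorname{tr}\big((DV^l)^2\big).$$
The matrix $DV^l$ is symmetric, so the trace equals $\|DV^l\|_{HS}^2$. By (4) and (6),
$$\sum_l\mathbb E(d^l)^2\le\mathcal E(r)+C\,\frac{t-u}{r-u}.$$
Since $\sum_l(f^l)^2\le1$, equation (7) and the Cauchy–Schwarz inequality give
$$I\le2\int_u^t\Big(\mathcal E(r)+C\frac{t-u}{r-u}\Big)^{1/2}dr\le2\sqrt{(t-u)I}+C(t-u).$$
Thus $I\le C(t-u)$, which proves the case $v=t$.

For general $v$ and $r<v$, split the integral defining $U_f(r,\cdot)$ at $q=v$. The first part is covered by the case just proved, with terminal time $v$. By (5), the Hessian of the second part has norm at most $C\log(\tau/(v-r))$. Squaring and integrating over $[u,v]$ finishes the proof. ∎

We now transfer this bound to the equation with drift. Girsanov's theorem gives no dimension-free bound on path space when $\theta>0$, so we use the driftless equation once more.

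**Lemma 7.** Let $g$ be as in Lemma 6, and let $X$ be a solution started at or before time $s$. For every stopping time $\rho\in[s,t]$,
$$\mathbb E\Big[\int_\rho^tg(r,X_r)\,dr\,\Big|\,\mathcal F_\rho\Big]\le C\tau .$$

*Proof.* The function $g$ is smooth, and $0\le U_g\le C\tau$ by Lemma 6. For $u<t$, put $\ell_j=2^{-j}(t-u)$ and write
$$U_g(u,\cdot)=\sum_{j\ge1}R_{\ell_j}\Big[\int_{u+\ell_j}^{u+2\ell_j}R_{r-u-\ell_j}[g(r,\cdot)]\,dr\Big].$$
Lemma 6 bounds the supremum of each bracket. Hence (5) gives
$$|DU_g(u,x)\Lambda^\theta|\le C\sum_{j\ge1}\ell_j^{\varepsilon}\big(1+\log(\tau/\ell_j)\big)^2\le C .$$
By Itô's formula, the conditional expectation in the statement equals
$$U_g(\rho,X_\rho)+\mathbb E\Big[\int_\rho^t(DU_g\,\Lambda^\theta B)(r,X_r)\,dr\,\Big|\,\mathcal F_\rho\Big],$$
which is at most $C\tau$. ∎

**The iteration.** Let $X=X^{s,x}$, $\delta_r=J_{s,r}(x)h$ and $\delta^*=\sup_{s\le r\le t}|\delta_r|$. Fix $[u,v]\subset[s,t]$. From now on define $U_f$ with terminal time $v$, and apply Lemmas 6 and 7 on $[u,v]$. Following [10], put
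$$\mathcal Tf=DU_f\,\Lambda^\theta B .$$
Let $\mathcal I(f)=\int_u^vDf(r,X_r)\delta_r\,dr$. Itô's formula for $DU_f(r,X_r)\delta_r$ gives
$$\mathcal I(f)=\mathcal I(\mathcal Tf)+DU_f(u,X_u)\delta_u+\int_u^vD^2U_f(r,X_r)[\delta_r,dW_r].\tag{8}$$

To bound the martingale, let $\|f\|_0\le1$ and set
$$A_r=\int_u^rg(q,X_q)\,dq,\qquad \zeta_r=\sup_{u\le q\le r}|\delta_q|^2,\qquad \Theta_r=\int_u^r\zeta_q\,dA_q .$$
The quadratic variation of the martingale is at most $\Theta_v$. For a stopping time $\rho\in[u,v]$,
$$\Theta_v-\Theta_\rho=\zeta_\rho(A_v-A_\rho)+\int_\rho^v(A_v-A_r)\,d\zeta_r .$$
Lemma 7 and optional projection give
$$\mathbb E[\Theta_v-\Theta_\rho\mid\mathcal F_\rho]\le C(v-u)\,\mathbb E[\zeta_v\mid\mathcal F_\rho].$$

We use Garsia's lemma [9, Ch. VI]: if a continuous adapted increasing process $\Theta$ starts at $0$ and satisfies $\mathbb E[\Theta_v-\Theta_\rho|\mathcal F_\rho]\le\mathbb E[\xi|\mathcal F_\rho]$ for all stopping times $\rho$, then $\|\Theta_v\|_q\le q\|\xi\|_q$ for $q\ge1$. It yields $\|\Theta_v\|_{p/2}\le C(v-u)\|\delta^*\|_p^2$. The Hilbert space Burkholder–Davis–Gundy inequality, (6) and (8) now give, for every smooth $f$,
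$$\|\mathcal I(f)-\mathcal I(\mathcal Tf)\|_p\le C\|f\|_0(v-u)^{1/2}\|\delta^*\|_p.\tag{9}$$

By (6), $\|\mathcal Tf\|_0\le C\tau^\varepsilon\|f\|_0\le\frac12\|f\|_0$ if $\tau$ is small. We also have $\mathcal I(\mathcal T^kf)\to0$ in $L^p$. Indeed, let $\phi_k(r)$ be the $C^1$-norm of $\mathcal T^kf(r,\cdot)$. By (5) and the identity $DR_tf=R_t(Df)S_t$,
$$\phi_{k+1}(r)\le C_{n,B}\int_r^v(q-r)^{-1/2}\phi_k(q)\,dq .$$
Iterating gives $\sup\phi_k\le(\sqrt\pi\,C_{n,B})^k\sup\phi_0/\Gamma(1+k/2)$, where $\Gamma$ is Euler's function. This tends to zero whatever the size of $C_{n,B}$.

Summing (9) over $f,\mathcal Tf,\mathcal T^2f,\dots$ therefore gives
$$\|\mathcal I(f)\|_p\le C\|f\|_0(v-u)^{1/2}\|\delta^*\|_p.\tag{10}$$
This is (3) with $\nu=0$. By Lemma 4, $\|\delta^*\|_p\le|h|+C\tau^\varepsilon\|\delta^*\|_p$. Since $\delta^*$ is bounded, $\|\delta^*\|_p\le2|h|$ for all $\tau\le\tau_0$, if $\tau_0$ is small enough. Inserting this in (10) proves Proposition 3 for $\alpha=0$. ∎

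## 4. Proof of Proposition 3 for $\alpha>0$

Now $a<1/2$ and $\sigma>a\gamma$. In place of (8) we use a special case of Lê's stochastic sewing lemma [14]. Sewing and auxiliary Sobolev norms were applied to (1) in [2]. Here we combine them with a gradient bound for the nonlinear transition semigroup.

**Lemma 8.** Let $\xi$ be a bounded, continuous, adapted $\mathbb R^m$-valued process. Suppose $\|\mathbb E[\xi_r|\mathcal F_q]\|_p\le N(r-q)^{-a}$ for $u\le q<r\le v$. Then
$$\Big\|\int_u^v\xi_r\,dr\Big\|_p\le CN(v-u)^{1-a}.$$

*Proof.* Let $I_k=\sum_i\mathbb E[\int_{t_i}^{t_{i+1}}\xi_r\,dr\,|\,\mathcal F_{t_i}]$, where $(t_i)$ divides $[u,v]$ into $2^k$ equal parts. Then $\|I_0\|_p\le CN(v-u)^{1-a}$. By continuity, $I_k\to\int_u^v\xi_r\,dr$ in $L^p$.

The difference $I_{k+1}-I_k$ is a sum of $2^k$ martingale differences, each of $L^p$-norm at most $CN(2^{-k}(v-u))^{1-a}$. Burkholder's inequality gives $\|I_{k+1}-I_k\|_p\le CN2^{-k(1/2-a)}(v-u)^{1-a}$. These bounds are summable. ∎

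For a bounded measurable deterministic $w:[u,t]\to\mathbb R^n$, let $\mathcal D^w_{u,t}(x)$ be the derivative at $z=0$ of $X^{u,x}_t$ when $W$ is replaced by $W+z\int_u^\cdot w_r\,dr$. It is linear in $w$ and solves
$$\dot{\mathcal D}_r=-\Lambda\mathcal D_r+\Lambda^\theta DB(r,X_r)\mathcal D_r+\Lambda^{-\gamma/2}w_r,\qquad\mathcal D_u=0 .$$

**Lemma 9.** Let $0<t-u\le2\ell\le1$. Suppose that, for all $r$ and $k$,
$$|\langle w_r,e_k\rangle|\le\frac2\ell\,\lambda_k^{\gamma/2}e^{-\lambda_k\ell/2}|\langle h,e_k\rangle| .\tag{11}$$
Then, for all $x$ and all smooth time-independent $f$,
$$\big|\mathbb E[Df(X^{u,x}_t)\mathcal D^w_{u,t}(x)]\big|\le C[f]_\alpha(t-u)^{-a}|h|_\sigma .$$

*Proof.* Put $\tau=t-u$ and $\mu_j=2^j\lambda_1$ for $j\ge0$. Let $w^j$ be the projection of $w$ on the modes with $\mu_j\le\lambda_k<2\mu_j$. Then
$$c_j:=\|w^j\|_{L^2(u,t)}\le C\tau^{1/2}\ell^{-1}\mu_j^{\gamma/2-\sigma}e^{-\mu_j\ell/2}|h|_\sigma .$$

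Fix $j$ with $c_j>0$. The standard Gaussian variable $\xi=c_j^{-1}\int_u^t\langle w^j_r,dW_r\rangle$ is independent of the process
$$W^\perp_r=W_r-W_u-\xi c_j^{-1}\int_u^rw^j_q\,dq .$$
Let $X(z)$ be the solution from $(u,x)$ driven by $W^\perp+zc_j^{-1}\int_u^\cdot w^j$. It is defined pathwise, and $X(\xi)=X^{u,x}$. Integration by parts in $\xi$ gives
$$\mathbb E[Df(X^{u,x}_t)\mathcal D^{w^j}_{u,t}(x)]=c_j\,\mathbb E\big[\xi\,\big(f(X_t(\xi))-f(X_t(0))\big)\big].\tag{12}$$

Let $\Delta=\sup_{u\le r\le t}|X_r(\xi)-X_r(0)|$. The mild equation gives
$$\Delta\le|\xi|\mu_j^{-\gamma/2}\tau^{1/2}+C\tau^{1-\theta}\Delta^\alpha .$$
The condition $\kappa<1$ says that $(1-\theta)/(1-\alpha)>(1+\gamma)/2$. Consequently
$$\Delta\le2|\xi|\mu_j^{-\gamma/2}\tau^{1/2}+C\tau^{\frac{1-\theta}{1-\alpha}}\le C(1+|\xi|)\,\tau^{1/2}\mu_j^{-\gamma/2}(1+\mu_j\ell)^{\gamma/2}.$$
The exponential in the bound for $c_j$ absorbs the powers of $1+\mu_j\ell$. So the norm of (12) is at most
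$$C[f]_\alpha\tau^{1-a}\ell^{-1}\mu_j^{a\gamma-\sigma}|h|_\sigma .$$
Sum over $j$, using $\sigma>a\gamma$ and $\tau\le2\ell$. ∎

Define
$$G(\tau)=\sup\ (t-s)^a\,\big|\mathbb E[Df(X^{s,x}_t)J_{s,t}(x)h]\big|,$$
where the supremum is over $0<t-s\le\tau$, $x\in\mathbb R^n$, $|h|_\sigma\le1$, and smooth $f:\mathbb R^n\to\mathbb R$ with $[f]_\alpha\le1$. Testing against unit vectors shows that the same bound applies to vector-valued $f$.

The function $G$ is nondecreasing. It is finite, because Bismut's formula
$$\mathbb E[Df(X_t)J_{s,t}h]=\frac1{t-s}\,\mathbb E\Big[\big(f(X_t)-f(S_{t-s}x)\big)\int_s^t\langle\Lambda^{\gamma/2}J_{s,r}h,dW_r\rangle\Big]$$
and the bound $\|X_t-S_{t-s}x\|_2\le C_{n,B}(t-s)^{1/2}$ give $G\le C_{n,B}$.

To obtain a dimension-free bound, we cancel the linear evolution of $h$ by a shift of the noise and estimate what remains. The use of such an inexact control is in the spirit of Hairer and Mattingly [12].

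**Step 1: the remainder.** Let $0<\ell\le\tau\le1/2$, $|h|_\sigma\le1$ and $X=X^{s,x}$. Take either $w=0$ or
$$w_r=-\frac2\ell\,\mathbf 1_{[s+\ell/2,\,s+\ell]}(r)\,\Lambda^{\gamma/2}S_{r-s}h.\tag{13}$$
Both choices satisfy (11). Put $\delta_r=J_{s,r}(x)h+\mathcal D^w_{s,r}(x)$. Then $\delta=\varphi+K$, where $K$ is as in Lemma 4 and
$$\varphi_r=S_{r-s}h+\int_s^rS_{r-q}\Lambda^{-\gamma/2}w_q\,dq .$$
In both cases $|\varphi_r|_\sigma\le1$. For the choice (13), $\varphi_{s+\ell}=0$.

Let $m_*=\sup_{s\le r\le s+\ell}\|\delta_r\|_{p,\sigma}<\infty$. For $s\le q<r\le s+\ell$,
$$\delta_r=J_{q,r}(X_q)\delta_q+\mathcal D^w_{q,r}(X_q).$$
The definition of $G$ and Lemma 9 therefore give
$$\big\|\mathbb E[Df(r,X_r)\delta_r\mid\mathcal F_q]\big\|_p\le C\|f\|_\alpha(r-q)^{-a}\big(1+G(\tau)m_*\big).$$
By Lemma 8, for $[u,v]\subset[s,s+\ell]$,
$$\Big\|\int_u^vDf(r,X_r)\delta_r\,dr\Big\|_p\le C\|f\|_\alpha(v-u)^{1-a}\big(1+G(\tau)m_*\big).\tag{14}$$
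Lemma 4 then gives $\|K_r\|_{p,\sigma}\le C_1\tau^\varepsilon(1+G(\tau)m_*)$ on $[s,s+\ell]$.

Suppose that
$$2C_1\tau^\varepsilon(1+G(\tau))^2\le1.\tag{15}$$
Then $m_*\le\frac32+\frac12m_*$, and so
$$m_*\le3,\qquad G(\tau)\,\|K_{s+\ell}\|_{p,\sigma}\le\tfrac32 .\tag{16}$$

**Step 2: doubling the time.** Assume (15), use the control (13), and let $t=s+2\ell$. Since $\varphi_{s+\ell}=0$,
$$J_{s,t}(x)h=J_{s+\ell,t}(X_{s+\ell})K_{s+\ell}-\mathcal D^w_{s,t}(x).$$
For $[f]_\alpha\le1$, conditioning on $\mathcal F_{s+\ell}$ and applying Lemma 9 gives
$$\big|\mathbb E[Df(X_t)J_{s,t}(x)h]\big|\le G(\tau)\ell^{-a}\|K_{s+\ell}\|_{p,\sigma}+C\ell^{-a}\le C\ell^{-a}.$$
Since $\ell\le\tau$ was arbitrary, (15) implies $G(2\tau)\le C_2$.

**Step 3: conclusion.** Choose $\tau_0\le1/2$ with $2C_1\tau_0^\varepsilon(1+C_2)^2\le1$. Because $G$ is bounded, (15) holds at $\tau=2^{-k}\tau_0$ for some large $k$. By Step 2 and the choice of $\tau_0$, it then holds at $2^{-k+1}\tau_0$. By induction it holds at $\tau_0$, and $G(\tau_0)\le C_2$. Now (14) and (16), with $w=0$ and $\tau=\tau_0$, prove Proposition 3. ∎

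## 5. Proof of Theorem 1

We return to $H$. Let $\pi_n$ be the projection on the first $n$ modes. Call $\tilde B$ *elementary* if $\tilde B(t,y)=b(t,\pi_ny)$ for some $n$ and some smooth $\mathbb R^n$-valued $b$ with $\|b\|_\alpha\le M$.

An elementary drift is Lipschitz in $y$, so (1) has a unique strong solution for it. The derivative $J_{s,t}$ of its flow is the finite-dimensional one on the first $n$ modes and $S_{t-s}$ on the others. Thus Proposition 5 holds for it on $H$.

For a progressively measurable $F$ with $|F|\le M$, put
$$Y^F_t=S_tx+\int_0^t\Lambda^\theta S_{t-r}F_r\,dr+Z_t .$$

**Lemma 10.** Let $\tilde X$ be the solution from $x$ with elementary drift $\tilde B$. For every stopping time $\rho\le T$,
$$\mathbb E\int_0^\rho|Y^F_t-\tilde X_t|\,dt\le C\,\mathbb E\int_0^\rho|F_r-\tilde B(r,Y^F_r)|\,dr .$$

*Proof.* Let $\Delta_r=F_r-\tilde B(r,Y^F_r)$. Pathwise,
$$Y^F_t-\tilde X_t=\int_0^tJ_{r,t}(Y^F_r)\Lambda^\theta\Delta_r\,dr .$$
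On the first $n$ modes, this is the nonlinear variation of constants formula for the ordinary differential equations obtained by subtracting $Z$. On the other modes it is the definition of $Y^F$.

The random field $J_{r,t}(\cdot)$ is independent of $\mathcal F_r$. Hence Proposition 5 gives
$$\mathbb E\big[\mathbf 1_{t\le\rho}|Y^F_t-\tilde X_t|\big]\le C\int_0^t(t-r)^{-\theta}\,\mathbb E\big[\mathbf 1_{r\le\rho}|\Delta_r|\big]\,dr .$$
Integrate in $t$. ∎

**Lemma 11.** Let $\|B\|_\alpha\le M$, and fix finitely many initial points. There are elementary $B_k$ such that
$$d_k:=\sup\ \mathbb E\int_0^T|B_k-B|(r,Y^F_r)\,dr\longrightarrow0,$$
where the supremum is over these initial points and all progressively measurable $F$ with $|F|\le M$.

*Proof.* First suppose that $B$ is uniformly continuous in $y$, uniformly in $t$. Mollify $\pi_kB(t,\pi_ky)$ in $\pi_ky$ at scale $1/k$. The resulting maps $B'_k$ converge pointwise to $B$. Fix a dense sequence $(y_i)$ in $H$. Extend $B_k'$ by zero outside $[0,T]$ and mollify in time, so finely that the result $B_k$ satisfies
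$$\int_0^T|B_k-B_k'|(t,y_i)\,dt\le2^{-k}\qquad(i\le k).$$
These operations increase neither $\|\cdot\|_\alpha$ nor the modulus of continuity in $y$. So the $B_k$ are elementary, and for almost every $t$ we have $B_k(t,\cdot)\to B(t,\cdot)$ uniformly on compact sets.

*Case $\alpha>0$.* The drift integral in $Y^F_t$ lies in a fixed compact set $\mathcal K=\{y:|y|_{(1-\theta)/2}\le C\}$. By dominated convergence,
$$\mathbb E\int_0^T\sup_{y\in\mathcal K}|B_k-B|(r,S_rx+Z_r+y)\,dr\to0 .$$

*Case $\alpha=0$.* We use the time-shifted Girsanov method; see [15]. Fix $t>0$ and define the adapted process
$$w_q=2\cdot\mathbf 1_{[t/2,t)}(q)\,\Lambda^{\theta+\gamma/2}S_{t-q}F_{2q-t}.$$
The substitution $r=2q-t$ shows that
$$Y_t^F=S_tx+\int_0^tS_{t-q}\Lambda^{-\gamma/2}(dW_q+w_q\,dq).$$
Since $2\theta+\gamma<1$, we have $\int_0^t|w_q|^2dq\le C$. Girsanov's theorem and the Cauchy–Schwarz inequality give, for Borel $\psi\ge0$,
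$$\mathbb E\psi(Y^F_t)\le C\big(\mathbb E\psi(S_tx+Z_t)^2\big)^{1/2}.$$

It therefore suffices to approximate $B$ in $L^2(\mathfrak m;H)$, where $\mathfrak m(dt,dy)=\sum_x\mathbb P(S_tx+Z_t\in dy)\,dt$ and the sum is over the given initial points. This is a finite Borel measure, so bounded Lipschitz maps are dense. Composing with the nearest-point projection onto the ball of radius $M$ keeps the approximants bounded by $M$. The first paragraph of the proof applies to each of them. ∎

Let $X^k$ be the solution with drift $B_k$, and write $\|\cdot\|_*$ for the norm of $L^1([0,T]\times\Omega;H)$.

**Uniqueness.** Any solution $X$ equals $Y^F$ with $F=B(\cdot,X)$. Lemmas 10 and 11 give $\|X-X^k\|_*\le Cd_k\to0$. Two solutions with the same $x$ and $W$ are thus limits of the same sequence. By continuity they are indistinguishable.

**Existence.** Work in the augmented filtration of $W$. We have $X^k=Y^{F^k}$ with $F^k=B_k(\cdot,X^k)$. Lemma 10 gives $\|X^k-X^l\|_*\le C(d_k+d_l)$. For each $j$,
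$$\|F^k-F^l\|_*\le d_k+d_l+2d_j+\operatorname{Lip}(B_j)\|X^k-X^l\|_* .$$
Letting $k,l\to\infty$ and then $j\to\infty$ shows that $(F^k)$ is Cauchy. Let $F$ be a progressively measurable limit with $|F|\le M$, and put $X=Y^F$.

By boundedness, $F^k\to F$ in $L^q([0,T]\times\Omega;H)$ for all finite $q$. Taking $q>1/(1-\theta)$ and using Hölder's inequality gives $\mathbb E\sup_t|X^k_t-X_t|\to0$. Finally,
$$\|F-B(\cdot,X)\|_*\le\|F-F^k\|_*+d_k+2d_j+\operatorname{Lip}(B_j)\|X^k-X\|_* .$$
Letting $k\to\infty$ and then $j\to\infty$ gives $F=B(\cdot,X)$ almost everywhere. So $X$ is a strong solution.

**The estimate (2).** Choose the $B_k$ for both $x$ and $y$. Integrating the first bound of Proposition 5 along the segment from $x$ to $y$ gives (2) for $B_k$, uniformly in $k$. Fatou's lemma gives it for $B$.

**Local assumptions.** For integers $R>|x|$, let $B^R(t,y)=B(t,P_Ry)$, where $P_R$ is the nearest-point projection onto the closed ball of radius $R$. Then $\|B^R\|_\alpha<\infty$. Let $X^R$ be the corresponding strong solution.

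Given a solution $X$ of (1), let $\rho_R=T\wedge\inf\{t:|X_t|\ge R\}$ and $F=B^R(\cdot,X)$. Then $X=Y^F$ on $[0,\rho_R]$. Lemma 10, applied to the elementary approximations of $B^R$, shows that $X=X^R$ on $[0,\rho_R]$. Almost surely $\rho_R=T$ for large $R$, so pathwise uniqueness follows.

The same argument shows that, for $R'>R$, the process $X^{R'}$ agrees with $X^R$ until its norm reaches $R$. Under linear growth, the singular Gronwall inequality gives $\sup_t|X^R_t|\le C(1+|x|+\sup_t|Z_t|)$ with $C$ independent of $R$. So almost surely the path $X^R$ does not depend on $R$ for large $R$, and the limit is a strong solution. ∎

## 6. Proof of Theorem 2

We build a drift in which each of a sequence of modes, once it rises above its noise level, pushes the next lower one above its noise level. Such a cascade may or may not arrive from infinite frequency at time zero.

**The drift.** If $\alpha=0$, replace it by a small positive number for which $\kappa>1$ still holds. So assume $0<\alpha<1$. Since $\kappa>1$, we can choose $\beta$ with
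$$\frac{1-\theta}{1-\alpha}<\beta<\frac{1+\gamma}2 .\tag{17}$$
By the assumption on the eigenvalues, there is a subsequence $(\mu_j)$ of $(\lambda_k)$ with $2\le\mu_{j+1}/\mu_j\le C$. Let $\hat e_j$ be the corresponding eigenvectors, and write $y_j=\langle y,\hat e_j\rangle$. Put $r_j=\mu_j^{-\beta}$ and $\chi(z)=\min\{1,(z-1)_+\}$. Define
$$B(y)=\sum_jr_j^\alpha\,\chi(y_{j+1}/r_{j+1})\,\hat e_j .$$
The $r_j$ decrease geometrically with bounded ratios. Hence $B$ is bounded, and
$$|B(y)-B(y')|^2\le C\sum_jr_j^{2\alpha}\min\{1,|y-y'|^2r_j^{-2}\}\le C|y-y'|^{2\alpha}.$$

**The size of the noise.** The coordinate $Z_j$ has the law of $\mu_j^{-(1+\gamma)/2}O(\mu_j\,\cdot)$, where $O$ is the scalar Ornstein–Uhlenbeck process with unit coefficients started at zero. Splitting time into unit intervals gives $\mathbb E\sup_{t\le\mu_jT}|O(t)|^q\le C_q(1+\mu_jT)$. Therefore
$$\mathbb P\Big(\sup_{t\le T}|Z_j(t)|>r_j\Big)\le C_q(1+\mu_jT)\,\mu_j^{-q(\frac{1+\gamma}2-\beta)} .$$
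This is summable for large $q$. By the Borel–Cantelli lemma and (17), there is an almost surely finite $j_0$ such that, for all $j\ge j_0$,
$$\sup_{t\le T}|Z_j(t)|\le r_j,\qquad(1-e^{-1})\mu_j^{\theta-1}r_j^\alpha\ge3r_j .\tag{18}$$

**Two solutions.** Outside the chosen subsequence, the coordinates of a solution from $0$ equal those of $Z$. On the subsequence, (1) is the fixed point problem $y=\Psi(y)$, where
$$\Psi(y)_j(t)=Z_j(t)+\mu_j^\theta r_j^\alpha\int_0^te^{-\mu_j(t-s)}\chi\big(y_{j+1}(s)/r_{j+1}\big)\,ds .$$
The map $\Psi$ preserves the coordinatewise order. Let $y^-$ and $y^+$ be given by this formula with $\chi$ replaced by $0$ and by $1$, respectively. The iterates $\Psi^k(y^-)$ increase, the iterates $\Psi^k(y^+)$ decrease, and all lie between $y^-$ and $y^+$.

By dominated convergence, the two limits are fixed points of $\Psi$. They are adapted to $W$. Their drifts are bounded in $H$ because $\sum_jr_j^{2\alpha}<\infty$. They therefore define continuous $H$-valued strong solutions $X^-$ and $X^+$.

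**They are different.** By (18) and induction on $k$, we have $\Psi^k(y^-)_j=Z_j$ for all $j\ge j_0$. Thus $X^-_j(t)\le r_j$ for all $j\ge j_0$ and $t\le T$.

Put $t_j=\sum_{i\ge j}\mu_i^{-1}$, which tends to $0$. We claim that every iterate $y=\Psi^k(y^+)$ satisfies
$$y_j(t)\ge2r_j\qquad(j\ge j_0,\ t_j\le t\le T).\tag{19}$$
For $k=0$ this follows from (18) and $t_j\ge\mu_j^{-1}$. Suppose (19) holds for $y$, and let $j\ge j_0$ and $t\ge t_j$. Since $t-\mu_j^{-1}\ge t_{j+1}$, we have $\chi(y_{j+1}/r_{j+1})=1$ on $[t-\mu_j^{-1},t]$. Hence
$$\Psi(y)_j(t)\ge-r_j+(1-e^{-1})\mu_j^{\theta-1}r_j^\alpha\ge2r_j .$$
This proves the claim, so $X^+$ satisfies (19).

For every $t\in(0,T]$, the Borel set $\{y\in H:\limsup_jy_j/r_j\le1\}$ therefore has probability one under the law of $X^-_t$ and probability zero under the law of $X^+_t$. ∎
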